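\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\gen}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newcommand{\restatedname}{}
\newtheorem*{restated}{\restatedname}
\newenvironment{restate}[2]
 {\renewcommand{\restatedname}{#1~\ref{#2}}\begin{restated}}{\end{restated}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ques}[equation]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\title{Lifts of veering actions and finitely generated positive cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the group of every non-trivial fibered knot has infinitely many left orders whose positive cones are finitely generated semigroups. For hyperbolic knots, such as the figure-eight, these are to our knowledge the first isolated orders on non-elementary Kleinian groups. They come from lifts to the line of the circle action that preserves the veering pair of the monodromy. The same method gives infinitely many closed hyperbolic 3-manifold groups, hence word hyperbolic groups, with a positive cone recognized by a finite state automaton. Conversely, a non-elementary Kleinian group with such a cone is a lattice.
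\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and Motivation}
Fibrations, taut foliations and pseudo-Anosov flows make the fundamental group of a hyperbolic 3-manifold act on the circle with invariant laminations \cite{Thu,CD,FSS}. Such an action can remember the whole manifold. Baik, Jung and Kim \cite{BJK} showed that a group acting cofinitely on a \emph{veering pair} of laminations is a hyperbolic 3-orbifold group. For veering triangulations, Manning, Schleimer and Segerman \cite{MSS} recovered the sphere at infinity from the circle.

We ask how much information is needed to specify an action of this kind. When the Euler class vanishes, the action lifts to the line and orders the group. A left order is encoded by its \emph{positive cone}, the semigroup of elements larger than the identity. The best one can hope for is that this semigroup is finitely generated. Then finitely many inequalities imply all the others, and the order is \emph{isolated} in the space of left orders. A weaker hope is that the cone is \emph{regular}, that is, represented by the language of a finite state automaton. Calegari \cite[\S8]{Cal} asked which kinds of machines can recognize a positive cone in a hyperbolic 3-manifold group.

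Few isolated orders are known. Dubrovina and Dubrovin \cite{DD} found finitely generated cones in braid groups, and Navas \cite{Nav} and Ito \cite{Ito13} found them in torus knot groups. Further examples are due to Dehornoy \cite{Deh} and Ito \cite{Ito16}. Isolated orders on $F_{2n}\times\ZZ$ and on the trefoil group were obtained from circle dynamics in \cite{MR,MMRT,Mat}. These constructions rely on central elements or on close substitutes for them, which a non-elementary Kleinian group does not have.

In negative curvature, the known results point in the opposite direction. There is no regular positive cone in a free product \cite{HS} or in a non-abelian limit group \cite{AABR}. No positive cone of a closed hyperbolic 3-manifold group is represented by a regular language of geodesics \cite{Cal}. More generally, no positive cone of an acylindrically hyperbolic group is represented by a regular language of quasigeodesics \cite{Su}. See also \cite{ARS}. As far as we know, two questions have remained open.
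\begin{itemize}
\item Can the fundamental group of a finite volume hyperbolic 3-manifold have a finitely generated positive cone, or any isolated left order?
\item Can a non-elementary word hyperbolic group have a regular positive cone?
\end{itemize}

\subsection{Main Results}
The answer to both questions is yes.

\subsubsection{Positive Cones of 3-Manifold Groups}
For the first question, every hyperbolic fibered knot is an example.

\begin{restate}{Theorem}{Thm:knot}
Let $G$ be the group of a fibered knot of genus $g\ge1$ in an integer homology sphere, with meridian $\mu$ and longitude $\lambda$. If $k$ is coprime to $2g-1$ and $|k|$ is large enough, then $G$ has a finitely generated positive cone whose least element is $\mu^{2g-1}\lambda^k$. In particular, $G$ has infinitely many isolated left orders. If the knot is hyperbolic, they fall into infinitely many orbits of $\operatorname{Aut}(G)$.
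\end{restate}

For fibered links we obtain regular cones (Theorem~\ref{Thm:link}). The second question is answered by closed manifolds.

\begin{restate}{Theorem}{Thm:closed}
Let $M$ be a closed hyperbolic 3-manifold with an $\RR$-covered Anosov flow whose stable and unstable foliations are transversely orientable. Then $\pi_1(M)$ has a regular positive cone. In particular, infinitely many closed hyperbolic 3-manifold groups have regular positive cones.
\end{restate}

All of these hyperbolic examples have finite volume, and this is necessary.

\begin{restate}{Corollary}{Cor:lattice}
A non-elementary Kleinian group with a regular positive cone is a lattice.
\end{restate}

\subsubsection{Extended Convergence Actions}
We use the \emph{extended convergence groups} of Thurston \cite[\S7]{Thu}. These act on the line, commute with the unit translation, and act properly on the triples $u<v<w<u+1$. We allow the line to be replaced by a periodic Cantor set, whose complementary intervals we call \emph{holes}. The action is \emph{uniform} if it is also cocompact on triples. The translation need not belong to the group, and this is how we avoid central elements.

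\begin{restate}{Theorem}{Thm:cone}
A group with a uniform extended convergence action on a periodic Cantor set has a regular positive cone. If it is transitive on holes, then it has a finitely generated positive cone.
\end{restate}

The idea is to join two group elements by a path that follows a horocycle in the space of triples. Such a path is monotone but far from geodesic, so it escapes the obstructions of \cite{Cal,Su}. It crosses a hole by running along the stabilizer of the hole. Because this stabilizer acts parabolically, the path always runs along it in the same direction.

It remains to find such actions. The group of a fibered knot acts on the boundary of the fiber group, and the lifts of this action to the line are indexed by an integer $k$. We show in Theorem~\ref{Thm:twist} that \emph{all but finitely many of these lifts are uniform extended convergence actions}, whatever the monodromy is. The proof is a discrete form of the cross-section criterion of Schwartzman and Fried \cite{Fri}. Changing a lift by a cohomology class goes back to \cite{Thu}. For monodromy of finite order it amounts to the finite covers of the circle used in \cite{MR,MMRT,Mat}.

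\subsection{Organization}
Part~\ref{Part:line} concerns actions on the line. We recall positive cones in Section~\ref{Sec:cones}, describe extended convergence actions in Section~\ref{Sec:ext}, and construct positive words in Section~\ref{Sec:words}. Part~\ref{Part:mfd} concerns 3-manifold groups. We study lifts in Section~\ref{Sec:lifts} and prove the main results in Section~\ref{Sec:main}. Section~\ref{Sec:next} records what we have not been able to decide.

\part{From Convergence Actions to Positive Cones}\label{Part:line}

\section{Left Orders and Positive Cones}\label{Sec:cones}

A \emph{positive cone} of a group $G$ is a subsemigroup $P$ with $G=P\sqcup\{1\}\sqcup P^{-1}$. It defines the left order in which $g<h$ means $g^{-1}h\in P$. The order is \emph{isolated} if some finite subset of $P$ lies in no other positive cone. One positive cone cannot properly contain another. Hence the order is isolated whenever $P$ is finitely generated as a semigroup.

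\begin{defn}
An \emph{automaton} over $G$ is a finite directed graph with edges labelled by elements of $G$, in which some vertices are declared initial and some terminal. A path from an initial to a terminal vertex is \emph{accepted}, and its \emph{value} is the product of its labels. A subset of $G$ is \emph{regular} if it is the set of values of the accepted paths of some automaton.
\end{defn}

A group with a regular positive cone is generated by the finitely many labels. By subdividing edges, we may take the labels in any finite symmetric generating set, so the definition agrees with the usual one. A finitely generated semigroup is regular.

A subset of a finitely generated group is \emph{coarsely connected} if it spans a connected subgraph of the Cayley graph for some finite generating set. The next observation is standard; see \cite{AABR}.

\begin{lem}\label{Lem:connected}
A regular subset $P$ of a finitely generated group is coarsely connected.
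\end{lem}
\begin{proof}
Every initial segment of an accepted path can be completed to an accepted path by adding a bounded number of edges. Doing this for the successive initial segments gives a sequence in $P$, with steps of bounded length, from a fixed finite set to the value of the path.
\end{proof}

\section{Extended Convergence Actions}\label{Sec:ext}

\subsection{Triples and Holes}
Let $z$ denote the translation $x\mapsto x+1$. Throughout this part, $K$ is either $\RR$ or a \emph{periodic Cantor set}, that is, the preimage of a Cantor subset of $\RR/\ZZ$. We set
\[
T=T(K)=\{(u,v,w)\in K^3: u<v<w<u+1\}.
\]

\begin{defn}
An action of a torsion-free group $G$ on $K$ is a \emph{uniform extended convergence action} if $G$ acts by increasing homeomorphisms commuting with $z$, and the induced action on $T$ is properly discontinuous and cocompact.
\end{defn}

We fix such an action. A \emph{hole} is the closure of a component of $\RR\setminus K$. Since $K$ has no isolated points, distinct holes are disjoint, and $K$ accumulates on both ends of each hole from the outside.

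\begin{lem}\label{Lem:hole}
Suppose that $K$ is a periodic Cantor set. Then there are finitely many $G$-orbits of holes. The stabilizer of a hole $[x^-,x^+]$ is infinite cyclic. It has a generator $a$ such that, for every $y\in K\cap(x^+-1,x^-)$, we have $ay<y$, and
\[
a^ny\to x^+-1\quad\text{and}\quad a^{-n}y\to x^-\qquad\text{as } n\to+\infty.
\]
\end{lem}
\begin{proof}
Choose a compact set $C_0\subset T$ with $GC_0=T$. Only finitely many holes occur as $[v,w]$ with $(u,v,w)\in C_0$, because these intervals lie in a bounded set and their lengths are bounded below. This proves the first claim.

Let $A$ be the stabilizer of $[x^-,x^+]$. Identify $I=K\cap(x^+-1,x^-)$ with the closed subset of $T$ formed by the triples $(y,x^-,x^+)$. The elements $g$ with $gC_0\cap I\neq\emptyset$ lie in finitely many cosets $Ag$, by the previous paragraph. So $A$ acts cocompactly on $I$. It also acts properly, and hence freely, as $G$ is torsion-free.

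Since $I$ is not compact, $A$ is infinite. An orbit of $A$ is closed and discrete in $I$, and $A$ acts on it simply transitively, preserving the order. Thus the orbit is ordered like $\ZZ$, its two ends tend to $x^+-1$ and $x^-$, and $A$ is generated by the element $a$ that takes each point of the orbit to its predecessor. Every other point of $I$ lies between two consecutive points of this orbit, and the remaining claims follow.
\end{proof}

\subsection{Stations}
The following notion lets us treat both kinds of $K$ at once.

\begin{defn}\label{Def:station}
If $K$ is a periodic Cantor set, the \emph{stations} are the holes. If $K=\RR$, we assume given a point $x$ whose orbit is dense and whose stabilizer is generated by an element $a$ for which $x$ is attracting from both sides. The \emph{stations} are then the points of $Gx$, regarded as degenerate intervals.
\end{defn}

Stations are pairwise disjoint, so they are linearly ordered. Choose representatives $m_1,\dots,m_q$ of their orbits and write $m_i=[x_i^-,x_i^+]$. Let $a_i$ be the generator of the stabilizer of $m_i$ given by Lemma~\ref{Lem:hole} or Definition~\ref{Def:station}, and put
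\begin{equation}\label{Eq:b}
b_i=\begin{cases}a_i^{-1}&\text{if $m_i$ is a hole,}\\ a_i&\text{if $m_i$ is a point.}\end{cases}
\end{equation}
In both cases, $a_i$ attracts the points of $K$ just to the right of $m_i$ towards $x_i^+$. Likewise, $b_i$ attracts those just to the left towards $x_i^-$.

\section{From Triples to Positive Words}\label{Sec:words}

\subsection{Subdividing Blocks}
A \emph{block} is a triple $(u,v,w)\in T$ in which $v$ is the right end of a station and $w$ is the left end of a station. We first show that every block can be cut by a station of comparable size.

\begin{lem}\label{Lem:subdivide}
There is a compact set $C\subset T$ with the following property. For every block $\beta=(u,v,w)$, there are $r\in G$ and an index $i$ such that $rm_i\subset(v,w)$ and $r^{-1}\beta\in C$.
\end{lem}
\begin{proof}
Let $(u,v,w)$ be any triple. If $(v,w)$ meets $K$, then it contains a station, and so does $(v',w')$ for every nearby triple $(u',v',w')$, with the same station. Otherwise $[v,w]$ is a hole, and it is contained in $[v',w']$ for every nearby triple.

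Choose a compact set $C_0$ with $GC_0=T$. Cover it by finitely many such neighborhoods, with stations $r_1m_{i_1},\dots,r_pm_{i_p}$, and let $C=\bigcup_j r_j^{-1}C_0$. Then every triple $\beta=(u,v,w)$ has $r$ and $i$ with $r^{-1}\beta\in C$ and $rm_i\subset[v,w]$. If $K=\RR$, the station lies in $(v,w)$ by construction. If $K\ne\RR$ and $\beta$ is a block, it does so because distinct holes are disjoint.
\end{proof}

We fix this set $C$. The next lemma says that a small triple next to a station stays close to the stabilizer of the station, and it tells us on which side.

\begin{lem}\label{Lem:anchor}
For each $i$ there are compact sets $C_i^+,C_i^-\subset T$ with the following properties.
\begin{enumerate}
\item Let $(u,v,w)\in C$ with $m_i\subset(v,w)$. Then
\begin{align*}
y\in K\cap(x_i^+,w]&\ \Longrightarrow\ a_i^{-n}(u,x_i^+,y)\in C_i^+\ \text{ for some } n\ge0,\\
y\in K\cap[v,x_i^-)&\ \Longrightarrow\ b_i^{-n}(u,y,x_i^-)\in C_i^-\ \text{ for some } n\ge0.
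\end{align*}
\item Let $u$ be any point of $K\cap(x_i^+-1,x_i^-)$. Then the first conclusion holds for all $y\in K$ close enough to $x_i^+$ on the right, and the second for all $y\in K$ close enough to $x_i^-$ on the left.
\end{enumerate}
\end{lem}
\begin{proof}
We drop the index $i$. Reflecting the line sends a triple $(u,v,w)$ to $(-u-1,-w,-v)$ and exchanges the roles of $a$ and $b$. So it suffices to construct $C^+$.

Choose $\epsilon>0$ such that $v-u\ge\epsilon$ and $u+1-w\ge\epsilon$ on $C$, and let
\[
U=K\cap[x^+-1+\epsilon,\ x^+-\epsilon].
\]
If $\epsilon$ is small, then $a$ attracts $K\cap(x^+,x^++\epsilon]$ to $x^+$. Moreover, $a^{-1}U\subset U$, and every point of $K\cap(x^+-1,x^-)$ is carried into $U$ by all large powers of $a^{-1}$. For a hole, these two claims follow from Lemma~\ref{Lem:hole} once $\epsilon<x^+-x^-$. For a point $x$, they hold because $x$ and $x-1$ are repelling fixed points of $a^{-1}$.

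Pick $y_*\in K\cap(x^+,x^++\epsilon/2)$ and define the compact set
\[
C^+=\{(u,x^+,y): u\in U,\ y\in K,\ ay_*\le y\le u+1-\epsilon/2\}.
\]
In the situation of (1), we have $u\in U$ and $y\le u+1-\epsilon$. If $y\ge ay_*$, take $n=0$. Otherwise there is $n\ge1$ with $ay_*\le a^{-n}y\le y_*$. Then $a^{-n}u\in U$, and so
\[
a^{-n}y\le x^++\epsilon/2\le a^{-n}u+1-\epsilon/2.
\]
This proves (1). For (2), choose $n$ in the same way. It tends to infinity as $y$ tends to $x^+$, so eventually $a^{-n}u\in U$ and the same estimate applies.
\end{proof}

\subsection{Positive Words}
For indices $i$ and $j$, define
\[
S_{ij}=\{s\in G:\ m_i<sm_j\ \text{ and }\ C_i^+\cap sC_j^-\neq\emptyset\}.
\]
These sets are finite, since $G$ acts properly discontinuously on $T$.

\begin{prop}\label{Prop:word}
Suppose that $m_i<gm_j$. Then there are $N\ge1$ and indices $i=i_0,i_1,\dots,i_N=j$ such that
\begin{equation}\label{Eq:word}
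g=a_{i_0}^{n_0}\,s_1\,a_{i_1}^{n_1}\,s_2\cdots s_N\,a_{i_N}^{n_N},
\qquad s_\ell\in S_{i_{\ell-1}i_\ell},\quad n_\ell\in\ZZ.
\end{equation}
If $K$ is a periodic Cantor set, all the exponents $n_\ell$ can be taken non-negative.
\end{prop}
\begin{proof}
\emph{Step 1: reduction to nearby stations.} If $m_i<hm_p<gm_j$, then expressions for $h$ and for $h^{-1}g$ concatenate to an expression for $g$. Any two stations are joined by an increasing finite sequence of stations in which consecutive terms $m,m'$ satisfy $m<m'<m+1$. For $K=\RR$ this follows from density. For a periodic Cantor set it holds because $m+1$ is a hole whenever $m$ is, and there is a hole between them. So we may assume that $gm_j<m_i+1$. We can then fix a point $u\in K$ with
\[
gx_j^+-1<u<x_i^-.
\]

\emph{Step 2: subdivision.} Start with the block $(u,x_i^+,gx_j^-)$. Lemma~\ref{Lem:subdivide} gives an element $r$ and a station which cuts this block into two blocks, both with first coordinate $u$. Now cut the leftmost block and the rightmost block in the same way, and repeat. Each time we record the element $r$ given by the lemma.

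We claim that the leftmost blocks $(u,x_i^+,w)$ shrink, that is, $w\to x_i^+$. The points $w$ decrease. If they did not tend to $x_i^+$, these blocks would stay in a compact subset of $T$. By proper discontinuity, only finitely many elements $r$ could then be used to cut them. This is impossible, since the stations used are distinct. Similarly, the rightmost blocks shrink to $gx_j^-$.

We stop when the leftmost block is small enough for Lemma~\ref{Lem:anchor}(2) to apply to $m_i$ and $u$, and the $g^{-1}$-image of the rightmost block is small enough for it to apply to $m_j$ and $g^{-1}u$. We have now found stations
\[
r_0m_{i_0}<r_1m_{i_1}<\dots<r_Nm_{i_N},
\]
where $r_0=1$, $r_N=g$, and the other $r_\ell$ are the recorded elements. Let $\beta_\ell$ be the block between $r_{\ell-1}m_{i_{\ell-1}}$ and $r_\ell m_{i_\ell}$.

\emph{Step 3: reading off the word.} For $0<\ell<N$, the blocks $\beta_\ell$ and $\beta_{\ell+1}$ are parts of the block that was cut by $r_\ell m_{i_\ell}$. So Lemma~\ref{Lem:anchor}(1) applies to their images under $r_\ell^{-1}$. Together with the stopping rule, this gives integers $p_\ell,q_\ell\ge0$ for $1\le\ell\le N$ such that
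\[
\bigl(r_{\ell-1}a_{i_{\ell-1}}^{p_\ell}\bigr)^{-1}\beta_\ell\in C_{i_{\ell-1}}^+
\qquad\text{and}\qquad
\bigl(r_\ell b_{i_\ell}^{q_\ell}\bigr)^{-1}\beta_\ell\in C_{i_\ell}^-.
\]
The element $s_\ell=\bigl(r_{\ell-1}a_{i_{\ell-1}}^{p_\ell}\bigr)^{-1}r_\ell b_{i_\ell}^{q_\ell}$ carries the second of these triples to the first, and it satisfies $m_{i_{\ell-1}}<s_\ell m_{i_\ell}$. Hence $s_\ell\in S_{i_{\ell-1}i_\ell}$. Finally,
\[
g=\prod_{\ell=1}^N r_{\ell-1}^{-1}r_\ell=\prod_{\ell=1}^N a_{i_{\ell-1}}^{p_\ell}\,s_\ell\,b_{i_\ell}^{-q_\ell}.
\]
By \eqref{Eq:b}, this has the form \eqref{Eq:word}. When the stations are holes, $b_{i_\ell}^{-q_\ell}=a_{i_\ell}^{q_\ell}$, so no exponent is negative.
\end{proof}

Since $G$ preserves the linear order on stations, the set
\begin{equation}\label{Eq:cone}
P=\{g\in G: m_1<gm_1\}\cup\{a_1^n:n>0\}
\end{equation}
is a positive cone. Its least element is $a_1$.

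\begin{prop}\label{Prop:regular}
In both cases of Definition~\ref{Def:station}, the cone $P$ is regular.
\end{prop}
\begin{proof}
Form a graph with vertices $1,\dots,q$, two loops labelled $a_i^{\pm1}$ at each vertex $i$, and an edge from $i$ to $j$ for each element of $S_{ij}$. A path from $i$ to $j$ that uses an edge of the last kind has a value $g$ with $m_i<gm_j$. By Proposition~\ref{Prop:word}, every such $g$ arises in this way. Two copies of the graph suffice to record whether such an edge has been used. So the first set in \eqref{Eq:cone} is regular. The second is regular too, and hence so is their union.
\end{proof}

\begin{thm}\label{Thm:cone}
A group with a uniform extended convergence action on a periodic Cantor set has a regular positive cone. If it is transitive on holes, then it has a finitely generated positive cone.
\end{thm}
\begin{proof}
Take the cone $P$ in \eqref{Eq:cone}, which is regular by Proposition~\ref{Prop:regular}. If there is one orbit of holes, then $q=1$. By Proposition~\ref{Prop:word}, the finite set $\{a_1\}\cup S_{11}\subset P$ generates $P$ as a semigroup.
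\end{proof}

\part{Positive Cones of 3-Manifold Groups}\label{Part:mfd}

\section{Lifting the Action of a Fibered Group}\label{Sec:lifts}

\subsection{The Central Extension}
Let $S$ be a compact connected oriented surface with non-empty boundary and negative Euler characteristic. Let $M$ be the mapping torus of an orientation preserving homeomorphism of $S$. Write $G=\pi_1(M)$ and $\Gamma=\pi_1(S)$, and let $\nu:G\to\ZZ$ be the surjection with kernel $\Gamma$.

A hyperbolic metric on $S$ with geodesic boundary identifies $\partial\Gamma$ with a Cantor subset of the circle $\RR/\ZZ$. Its complementary intervals correspond to the boundary components of the universal cover $\widetilde S$. The group $G$ acts on $\widetilde S$ by the lifts of powers of the monodromy. Hence it acts on $\partial\Gamma$, preserving the cyclic order. The stabilizers of the complementary intervals are the peripheral subgroups of $G$.

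Let $K\subset\RR$ be the preimage of $\partial\Gamma$. Let $\widehat G$ be the group of pairs consisting of an element of $G$ and an increasing homeomorphism of $K$ that lifts its action. We obtain a central extension
\begin{equation}\label{Eq:ext}
1\longrightarrow\gen z\longrightarrow\widehat G\longrightarrow G\longrightarrow1.
\end{equation}
We regard $\nu$ as a homomorphism on $\widehat G$, and denote its kernel by $\widehat\Gamma$.

The quotient $T(K)/\gen z$ is the space of positively ordered triples of distinct points of $\partial\Gamma$. The free group $\Gamma$ acts on this space properly discontinuously and cocompactly, as one sees by sending a triple to its center in a Cayley tree. Therefore $\widehat\Gamma$ acts properly discontinuously and cocompactly on $T=T(K)$.

\begin{lem}\label{Lem:split}
If $M$ is the exterior of a link in an integer homology sphere, then there is a homomorphism $\psi_0:\widehat G\to\ZZ$ with $\psi_0(z)=1$.
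\end{lem}
\begin{proof}
We must show that the class of \eqref{Eq:ext} in $H^2(G;\ZZ)=H^2(M;\ZZ)$ vanishes. Each peripheral subgroup lifts to $\widehat G$, by choosing the lifts that preserve a given hole. So the class restricts to zero on $\partial M$. By Poincar\'e--Lefschetz duality, the kernel of $H^2(M)\to H^2(\partial M)$ is isomorphic to the cokernel of $H_1(\partial M)\to H_1(M)$. This cokernel is zero, since $H_1(M)$ is generated by meridians.
\end{proof}

\subsection{Twisted Lifts}
Suppose that $\psi_0:\widehat G\to\ZZ$ is a homomorphism with $\psi_0(z)=1$. For $k\in\ZZ$, put
\[
\psi_k=\psi_0-k\nu\qquad\text{and}\qquad G_k=\ker\psi_k.
\]
As $\psi_k(z)=1$, the group $G_k$ projects isomorphically onto $G$. So each $k$ gives an action of the torsion-free group $G$ on $K$.

\begin{thm}\label{Thm:twist}
If $|k|$ is large enough, the action of $G_k$ on $K$ is a uniform extended convergence action.
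\end{thm}
\begin{proof}
Choose a compact set $D\subset T$ with $\widehat\Gamma D=T$. Since $\widehat\Gamma$ acts properly discontinuously, each of its cosets contains only finitely many elements $f$ with $fD\cap D\ne\emptyset$. So we may define
\[
c=\max\{|\psi_0(f)|:\ f\in\widehat G,\ |\nu(f)|\le1,\ fD\cap D\neq\emptyset\}.
\]
Assume that $|k|>c$. For $\theta\in T$ and $n\in\ZZ$, the set
\[
E_n(\theta)=\{h\in\widehat G:\ \nu(h)=n,\ h^{-1}\theta\in D\}
\]
is non-empty. Choose any elements $h_n\in E_n(\theta)$. Then $f=h_n^{-1}h_{n+1}$ satisfies $\nu(f)=1$ and $fD\cap D\ne\emptyset$. Therefore
\begin{equation}\label{Eq:drift}
\bigl|\psi_k(h_{n+1})-\psi_k(h_n)+k\bigr|\le c\qquad\text{for all } n\in\ZZ.
\end{equation}

\emph{Cocompactness.} By \eqref{Eq:drift}, the integers $\psi_k(h_n)$ form a strictly monotone sequence with steps of size at most $2|k|$. So there is $n$ such that $j=\psi_k(h_n)$ satisfies $|j|\le|k|$. Then $h=h_nz^{-j}$ lies in $G_k$, and $h^{-1}\theta\in z^jD$. Thus the $G_k$-translates of the compact set $\bigcup_{|j|\le|k|}z^jD$ cover $T$.

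\emph{Proper discontinuity.} Let $B\subset T$ be compact, and choose a finite set $F\subset\widehat\Gamma$ with $B\subset FD$. Suppose that $h\in G_k$ and $\theta\in B\cap hB$, and put $n=\nu(h)$. There are $f,f'\in F$ with $f\in E_0(\theta)$ and $hf'\in E_n(\theta)$. If $n\neq0$, apply \eqref{Eq:drift} to a sequence with $h_0=f$ and $h_n=hf'$. This gives
\[
(|k|-c)\,|n|\le|\psi_k(hf')-\psi_k(f)|=|\psi_k(f')-\psi_k(f)|.
\]
So $|n|$ is bounded independently of $h$, and $h$ lies in one of finitely many cosets of $\widehat\Gamma$. Each coset contains only finitely many $h$ with $B\cap hB\ne\emptyset$.
\end{proof}

\section{Positive Cones and Kleinian Groups}\label{Sec:main}

\subsection{Fibered Knots and Links}

\begin{thm}\label{Thm:link}
Let $G$ be the group of a fibered link in an integer homology sphere whose fiber has negative Euler characteristic. Then $G$ has a regular positive cone.
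\end{thm}
\begin{proof}
Combine Lemma~\ref{Lem:split}, Theorem~\ref{Thm:twist} and Theorem~\ref{Thm:cone}.
\end{proof}

\begin{thm}\label{Thm:knot}
Let $G$ be the group of a fibered knot of genus $g\ge1$ in an integer homology sphere, with meridian $\mu$ and longitude $\lambda$. If $k$ is coprime to $2g-1$ and $|k|$ is large enough, then $G$ has a finitely generated positive cone whose least element is $\mu^{2g-1}\lambda^k$. In particular, $G$ has infinitely many isolated left orders. If the knot is hyperbolic, they fall into infinitely many orbits of $\operatorname{Aut}(G)$.
\end{thm}
\begin{proof}
Replacing a finitely generated cone by its inverse inverts its least element, and both signs of $k$ are allowed. So the statement does not depend on the orientations of $\mu$ and $\lambda$.

The fiber has connected boundary, so $\widehat G$ is transitive on holes. Choose a hole $m$ over the interval stabilized by $\gen{\mu,\lambda}$. The stabilizer $\widehat A$ of $m$ in $\widehat G$ projects isomorphically onto $\gen{\mu,\lambda}$. Let $\hat\mu,\hat\lambda\in\widehat A$ be the corresponding lifts, with $\nu(\hat\mu)=1$ and $\nu(\hat\lambda)=0$. Take $\psi_0$ from Lemma~\ref{Lem:split}. After subtracting a multiple of $\nu$, we have $\psi_0(\hat\mu)=0$.

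The longitude is the product of the commutators of standard generators of $\Gamma$. The same product of commutators of lifts equals $\hat\lambda z^{\pm(2g-1)}$, because the relative Euler number of a hyperbolic structure on $S$ is $\pm\chi(S)$ \cite{Gol}. Since $\psi_0$ kills commutators, we may orient $\lambda$ so that $\psi_0(\hat\lambda)=2g-1$. Hence
\[
\psi_k(\hat\mu^p\hat\lambda^q)=-kp+(2g-1)q.
\]

If $k$ is coprime to $2g-1$, then $\psi_k(\widehat A)=\ZZ$. So $\widehat G=G_k\widehat A$, and $G_k$ is transitive on holes. The stabilizer of $m$ in $G_k$ is generated by $\hat\mu^{2g-1}\hat\lambda^k$. If also $|k|$ is large, then Theorem~\ref{Thm:twist} and the proof of Theorem~\ref{Thm:cone} show that the cone \eqref{Eq:cone} of $G_k\cong G$, with $m_1=m$, is finitely generated. Either this cone or its inverse has least element $\mu^{2g-1}\lambda^k$.

These cones are distinct, because their least elements are. If the knot is hyperbolic, then distinct elements of $\gen{\mu,\lambda}$ are not conjugate in $G$, and $\operatorname{Out}(G)$ is finite by Mostow--Prasad rigidity. So each orbit of $\operatorname{Aut}(G)$ contains only finitely many of these cones.
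\end{proof}

\begin{rmk}
Suppose that the knot is hyperbolic. Collapsing the complementary intervals of $\partial\Gamma$ gives a circle on which the invariant laminations of the monodromy form a veering pair. The collapsed intervals become the pivots of its crowns. The orders above are therefore obtained by lifting a veering action to the line and following the orbit of a pivot. By Lemma~\ref{Lem:hole}, the least positive element is parabolic in the classification of \cite{BJK}.
\end{rmk}

\subsection{Closed Manifolds}
An Anosov flow on a closed 3-manifold $M$ is \emph{$\RR$-covered} if the leaf space of its weak stable foliation in $\widetilde M$ is a line. We use three known facts.
\begin{enumerate}
\item An $\RR$-covered Anosov flow is transitive, so all its stable leaves are dense. Either it is orbit equivalent to a suspension, or it is \emph{skew} \cite{Bar,Fen}.
\item Suppose that the flow is skew and its foliations are transversely orientable. Then the stable leaf space can be identified with $\RR$ so that $\pi_1(M)$ acts by increasing homeomorphisms commuting with $z$, properly discontinuously and cocompactly on $T(\RR)$. See \cite[\S7]{Thu} and \cite[\S1]{BFM}.
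\item Infinitely many closed hyperbolic 3-manifolds carry $\RR$-covered Anosov flows \cite{Fen}.
\end{enumerate}

\begin{thm}\label{Thm:closed}
Let $M$ be a closed hyperbolic 3-manifold with an $\RR$-covered Anosov flow whose stable and unstable foliations are transversely orientable. Then $\pi_1(M)$ has a regular positive cone. In particular, infinitely many closed hyperbolic 3-manifold groups have regular positive cones.
\end{thm}
\begin{proof}
A hyperbolic manifold is not a torus bundle, so the flow is skew by (1). By (2), $\pi_1(M)$ has a uniform extended convergence action on $\RR$. Let $x$ be the stable leaf of a lift of a closed orbit. The orbit of $x$ is dense by (1). Its stabilizer is infinite cyclic, generated by the closed orbit. As the closed orbit is hyperbolic, $x$ is an attracting fixed point of one of the two generators. So Definition~\ref{Def:station} is satisfied, and Proposition~\ref{Prop:regular} gives a regular positive cone.

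For the last claim, pass to covers of degree at most four of the manifolds in (3) to orient the foliations. A closed hyperbolic 3-manifold covers only finitely many manifolds, so infinitely many of these covers are distinct.
\end{proof}

\begin{rmk}\label{Rmk:notisolated}
These regular orders are not isolated. Take points $y_n\to x$ with trivial stabilizers, to the left of $x$. The cones $\{g:gy_n>y_n\}$ converge to the cone \eqref{Eq:cone}. They differ from it, since they have no least element by minimality of the action. So the parabolic stabilizer in Theorem~\ref{Thm:cone} is essential for finite generation.
\end{rmk}

\subsection{Groups of Infinite Covolume}
Limit groups have no coarsely connected positive cone unless they are abelian \cite{AABR}. The following obstruction covers all the remaining Kleinian groups. The orthogonalization in its proof is borrowed from Linnell \cite{Lin}.

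\begin{prop}\label{Prop:ltwo}
If an infinite finitely generated group $G$ has a coarsely connected positive cone $P$, then its first $\ell^2$-Betti number vanishes.
\end{prop}
\begin{proof}
Choose a finite generating set $X\subset P$ such that $P$ spans a connected subgraph of the Cayley graph. Let $e(g,s)$ be the edge from $g$ to $gs$, where $s\in X$. Let $Z$ be the space of $\ell^2$-cycles and let $B\subset Z$ be the closed span of the finite cycles. In terms of von Neumann dimension,
\[
b_1^{(2)}(G)=\dim Z-\dim B\qquad\text{and}\qquad\dim Z=|X|-1.
\]

Fix $s_0\in X$. For $s\in X\setminus\{s_0\}$, complete $e(1,s)-e(1,s_0)$ to a cycle $c_s$ by adding a path in $P$ from $s$ to $s_0$. Let $B_g$ be the closed span of all the cycles $hc_s$ with $h>g$. Its elements vanish on the edges $e(g,s')$, $s'\in X$. Let $u_{g,s}\in B$ be the component of $gc_s$ orthogonal to $B_g$. By left invariance, $u_{g,s}=gu_{1,s}$.

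On the edges $e(g,s')$, the vector $u_{g,s}$ agrees with $e(g,s)-e(g,s_0)$. So for fixed $g$ these $|X|-1$ vectors are linearly independent. If $g<h$, then $u_{h,s'}\in B_g$, so $u_{h,s'}$ is orthogonal to $u_{g,s}$. Hence $B$ contains an equivariant isometric copy of $\ell^2(G)^{|X|-1}$, and $\dim B=\dim Z$.
\end{proof}

\begin{cor}\label{Cor:lattice}
A non-elementary Kleinian group with a regular positive cone is a lattice.
\end{cor}
\begin{proof}
Such a group $G$ is finitely generated and torsion-free. Suppose that it is not a lattice. Then an aspherical compact core of the quotient manifold has a boundary component of genus at least two. So $G$ has a finite two-dimensional classifying space with $\chi(G)<0$, and $b_1^{(2)}(G)\ge-\chi(G)>0$. This contradicts Lemma~\ref{Lem:connected} and Proposition~\ref{Prop:ltwo}.
\end{proof}

\section{Next step}\label{Sec:next}

We have not produced an isolated order on a closed hyperbolic 3-manifold group, and our method cannot. If $G$ is transitive on holes, then an element that carries a hole $m$ to $m+1$ commutes with the stabilizer of $m$. So $G$ contains $\ZZ\times\ZZ$. Remark~\ref{Rmk:notisolated} points in the same direction.

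\begin{ques}
Can a non-elementary word hyperbolic group have a finitely generated positive cone?
\end{ques}

Our proof of Theorem~\ref{Thm:twist} uses the fibration, but its statement makes sense for other veering pairs, once the pivots are opened up into holes.

\begin{ques}
Let $G$ act cofinitely on a veering pair with a single orbit of pivots and with vanishing Euler class. Which lifts of the action give finitely generated positive cones? Does every knot group have an isolated left order?
\end{ques}

Finally, a converse to Theorem~\ref{Thm:closed} would recover a flow from an automaton, in the spirit of the reconstruction theorems of \cite{BJK,BFM}.

\begin{ques}
If a closed hyperbolic 3-manifold group has a regular positive cone, must the manifold carry an $\RR$-covered Anosov flow?
\end{ques}

\end{document}
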